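\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\cG{{\mathcal G}}
\def\ind{{\mathbf 1}}
\def\be{{\mathbf e}}
\def\lra{\leftrightarrow}
\newcommand\bp[1]{\noindent{\em Proof{#1}.}\quad}
\def\ep{\hfill$\Box$\medskip}

\title{Matchings on large tori:\\ the Poisson--Dirichlet law for alternating cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two independent uniform perfect matchings of the torus $(\Z/L\Z)^d$ form a collection of disjoint alternating cycles. Quitmann and Taggi (2023) showed that for $d\ge3$ some of these cycles have length proportional to the volume. The joint law of such lengths is conjectured to be Poisson--Dirichlet, here and in many other loop models. We prove this conjecture for the double-dimer model in every dimension $d\ge3$. The cycle lengths, divided by a deterministic fraction of the volume, converge to the Poisson--Dirichlet law with parameter one, and cycles of intermediate length cover a vanishing proportion of the vertices. The proof takes place in the local weak limit, where long cycles appear as unions of infinite paths. We show that these paths are all linked by local switches, and that operating a typical switch performs a step of the uniform split-merge chain.
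\end{abstract}

\section{Introduction}

A \textit{perfect matching} of a graph is a set of edges covering each vertex exactly once. When two perfect matchings $M,M'$ of a finite graph are superposed, the multigraph $\Sigma=M+M'$ splits into doubled edges and disjoint \textit{cycles}, whose edges come alternately from $M$ and $M'$. If $M$ and $M'$ are independent and uniform, this is the \textit{double-dimer model}. Its cycles carry the correlations of a uniform perfect matching. Indeed the two matchings may be exchanged along any cycle, so two edges can only be correlated through the event that one cycle contains both.

Uniform perfect matchings are the zero-temperature limit of the monomer-dimer model. At positive temperature that model has no phase transition \cite{HL}, and Bordenave, Lelarge and Salez \cite{BLS} proved that it depends continuously on the graph for the local weak topology of \cite{AS,BS}. They also showed that correlation decay may fail at zero temperature, although the size of a maximum matching can still be read off the local limit. We study the form that this failure takes on the cubic lattice. There the local limit of $\Sigma$ contains infinite paths, and the question is how they are joined into cycles of the finite graph.

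The model case is the complete bipartite graph. Two perfect matchings of this graph differ by a uniform permutation, so the normalized cycle lengths converge to the \textit{Poisson--Dirichlet law} $\mathrm{PD}(1)$. This is the law of the decreasing rearrangement of
$$U_1,\quad (1-U_1)U_2,\quad (1-U_1)(1-U_2)U_3,\quad\ldots$$
where the $U_i$ are independent and uniform on $[0,1]$. It has been conjectured that geometry makes no difference in dimension three or more: in lattice permutations and related loop models, the long cycles should cover a deterministic fraction of space and share it according to a Poisson--Dirichlet law \cite{GUW,GLU,Nahum}. The predicted parameter for double dimers is one. The heuristic reason is that local rearrangements should split and merge long cycles as if they acted at independent uniform positions.

The conjecture has been proved in mean field \cite{Schramm,BKLM}, for the annealed spatial permutations associated with the ideal Bose gas \cite{BU,EP}, and for the interchange process at large times in dimension at least five \cite{ES}. Some of the predicted correlations were verified for random wire models in \cite{BenU}. For dimers in dimension $d\ge3$, Taggi \cite{Taggi} proved long-range order of monomer correlations by reflection positivity; see \cite{SS} for earlier work and \cite{KTW} for general weights. Quitmann and Taggi \cite{QT} deduced that macroscopic cycles occur with positive probability. These results leave open whether such cycles occur with high probability, how many there are, and whether their total length is concentrated. We determine their joint law for every $d\ge3$. To our knowledge, this is the first proof of the conjecture for a three-dimensional lattice model of mutually excluding loops.

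We do not try to describe an individual cycle, for instance by comparing it with a random walk. Reflection positivity is used to show that long cycles are evenly spread in space. The split-merge heuristic is then made exact in the local weak limit, by comparing ergodic averages along the two halves of an infinite path before and after a local rearrangement. Exchanging matchings along infinite paths is an idea of Sheffield \cite{Sheffield} and of Chandgotia, Sheffield and Wolfram \cite{CSW}. The comparison of ergodic averages is in the spirit of \cite{BK,LS}.

The results are stated in Section \ref{sec:res}. Section \ref{sec:mono} contains the estimates on the finite torus, and Section \ref{sec:limit} studies the local limit. Switches are constructed in Section \ref{sec:switch}, and Section \ref{sec:proof} completes the proofs.

\section{Results}\label{sec:res}

Fix $d\ge3$. For even $L\ge4$, let $\T=(\Z/L\Z)^d$ with its nearest-neighbour edges, and put $n=L^d$. A vertex is \textit{black} if the sum of its coordinates is even, and \textit{white} otherwise. For $S\subseteq\T$, let $Z(S)$ be the number of perfect matchings of $\T\setminus S$, and set
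$$G(S)=\frac{Z(S)}{Z(\emptyset)}.$$
The \textit{monomer correlation} is $g(v)=G(\{0,v\})$ for white $v$, and $g(v)=0$ for black $v$. Let $\bar g$ be the mean of $g$ over the white vertices, and define
$$\varrho_L=2d\,\bar g .$$
Let $M,M'$ be independent uniform perfect matchings of $\T$. We write $\ell_1\ge\ell_2\ge\ldots$ for the lengths of the cycles of $\Sigma=M+M'$, followed by zeros.

\begin{theorem}\label{th:PD}
For every $d\ge3$, as $L\to\infty$ through even values,
$$\frac{1}{\varrho_L\,L^d}\,(\ell_1,\ell_2,\ldots)\ \xrightarrow{\ \ d\ \ }\ \mathrm{PD}(1),$$
in $\ell^2$ and hence in the sense of finite-dimensional distributions.
\end{theorem}

The second result says that a typical vertex lies either on a component of bounded size or on a macroscopic cycle. Let $\ell(0)$ be the number of vertices in the component of the origin.

\begin{theorem}\label{th:gap}
For every $d\ge3$,
$$\lim_{K\to\infty}\ \limsup_{L\to\infty}\ \PP\left(K<\ell(0)<L^d/K\right)=0 .$$
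\end{theorem}

Together, the two theorems show that the origin lies on a long cycle with probability $\varrho_L+o(1)$. Given this event, $\ell(0)/(\varrho_LL^d)$ is asymptotically uniform on $[0,1]$. The normalization $\varrho_L$ stays bounded away from zero by (\ref{eq:lro}) below. We do not prove here that it converges.

We use two results of Taggi \cite{Taggi}, in the arXiv version which corrects the treatment of $d=3$. The first is his Key Inequality, in the case of dimers. With $\Delta$ the discrete Laplacian, every $v\colon\T\to\R$ satisfies
\begin{equation}\label{eq:ir}
\sum_{x,y\in\T}g(y-x)\,(\Delta v)_x(\Delta v)_y\ \le\ \sum_{\{x,y\}\text{ edge}}(v_x-v_y)^2 .
\end{equation}
The second is long-range order:
\begin{equation}\label{eq:lro}
\liminf_{L\to\infty}\bar g>0 .
\end{equation}
The other results that we quote are classical, and are stated where they are needed.

Throughout, $\be_1,\ldots,\be_d$ are the unit vectors and $\Lambda_r=[-r,r]^d\cap\Z^d$. The edge $\{x,x+\be_i\}$ is \textit{based} at $x$. For a function $\chi$ on edges, $D_{x,r}(\chi)$ is its mean over the edges based in $x+\Lambda_r$. Sets of edges are identified with their indicators. Unless otherwise stated, the constants $c,C>0$ depend only on $d$.

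\section{Monomer correlations on the torus}\label{sec:mono}

\subsection{Two monomers}

A \textit{half-torus} is a set $H=\{x:a<x_i\le a+L/2\}$. The \textit{depth} of $x\in H$ is its distance to $\T\setminus H$. Let $\theta$ be the reflection that exchanges $H$ with its complement and maps each edge between them to itself. For $S\subseteq H$ and a set $A$ of such edges, let $\Psi_S(A)$ be the number of matchings that cover exactly $H\setminus S$ and the outer endpoints of $A$, and that leave $H$ exactly through $A$. Then
\begin{equation}\label{eq:rp}
Z(S\cup\theta S')=\sum_A\Psi_S(A)\Psi_{S'}(A)=\langle\Psi_S,\Psi_{S'}\rangle\qquad(S,S'\subseteq H).
\end{equation}

\begin{lemma}\label{lm:two}
We have $G(S)\le1$ for every $S\subseteq\T$, and $\sum_{v\text{ white}}|g(v)-\bar g|^4\le C$.
\end{lemma}

\bp{} By (\ref{eq:rp}), $Z(S\cup\theta S')^2\le Z(S\cup\theta S)Z(S'\cup\theta S')$ for every half-torus. The chessboard estimate \cite{FILS} turns these inequalities into
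$$Z(S)\le Z(\T)^{|S|/n}Z(\emptyset)^{1-|S|/n}.$$
Since $Z(\T)=1$, the first claim follows.

Let $\lambda(k)=\sum_i(2-2\cos k_i)$ and $\pi=(\pi,\ldots,\pi)$. By (\ref{eq:ir}), the Fourier transform of $g$ satisfies $\hat g(k)\le1/\lambda(k)$ for $k\ne0$. As $g$ vanishes on black vertices, $\hat g(k+\pi)=-\hat g(k)$. Hence
$$|\hat g(k)|\le\lambda(k)^{-1}+\lambda(k+\pi)^{-1}\qquad(k\ne0,\pi).$$
The transform of $g-\bar g\ind_{\rm white}$ is $\hat g\ind_{k\ne0,\pi}$. For $d\ge3$ we have $n^{-1}\sum_{k\ne0}\lambda(k)^{-4/3}\le C$, so the Hausdorff--Young inequality gives the second claim. \ep

\subsection{Four monomers}

A monomer can be moved at almost no cost, as long as a half-torus separates it from all the others.

\begin{lemma}\label{lm:move}
Let $x,x'\in H$ have the same colour and depth at least $r$, and let $S\subseteq\T\setminus H$. Then
$$|G(S\cup\{x\})-G(S\cup\{x'\})|\le Cr^{-1/8}.$$
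\end{lemma}

\bp{} Normalize the scalar product by $Z(\emptyset)$. Let $y_1,\ldots,y_{L/2}$ be the successive vertices of a line crossing $H$, and put $a_j=\|\Psi_{y_j}\|^2=g((2j-1)\be_1)$. Since $a_j=\langle\Psi_{y_{j-1}},\Psi_{y_{j+1}}\rangle$, the sequence $(a_j)$ is convex. It is also symmetric, so it is non-increasing up to its midpoint, as observed in \cite{LT}. Lemma \ref{lm:two} then gives
$$\|\Psi_y\|^2\le\bar g+Cr^{-1/4}\qquad\text{for every $y$ of depth at least $r$.}$$
At least $r$ vertices $y\in H$ have the colour and the depth of $x$. By Lemma \ref{lm:two} again, for one of them both $\langle\Psi_x,\Psi_y\rangle=g(x-\theta y)$ and $\langle\Psi_{x'},\Psi_y\rangle=g(x'-\theta y)$ are at least $\bar g-Cr^{-1/4}$. Thus $\Psi_x$ and $\Psi_{x'}$ are both within $Cr^{-1/8}$ of $\Psi_y$. The difference to be bounded is $\langle\Psi_x-\Psi_{x'},\Psi_{\theta S}\rangle$, and $\|\Psi_{\theta S}\|^2=G(S\cup\theta S)\le1$. \ep

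\begin{lemma}\label{lm:four}
There are numbers $c_L\in[0,1]$ with the following property. If $S\subset\Z^d$ consists of two black and two white vertices whose first coordinates differ pairwise by at least $r$, then
$$\limsup_{L\to\infty}|G(S)-c_L|\le Cr^{-1/8}.$$
\end{lemma}

\bp{} Let $K=\lfloor L/20\rfloor$. Consider the black targets $\pm2K\be_2$ and the white targets $\be_2\pm2K\be_3$, and let $c_L$ be the value of $G$ at these four points. Translate $S$ by a fixed even vector so that its first coordinates exceed $r$.

We move the points of $S$ to the targets, in decreasing order of their first coordinates. To move $x$ to a free target $t$ of the same colour, first move it to $t+2K\be_1$, within the half-torus $\{y:x_1-r<y_1\le x_1-r+L/2\}$. Then move it to $t$, within the half-torus $\{y:K<\pm y_j\le K+L/2\}$ that contains $t$, where $j\in\{2,3\}$. For large $L$, each of these eight moves satisfies the assumptions of Lemma \ref{lm:move}. \ep

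\subsection{From monomers to cycles}

Given an ordered pair of matchings, orient the edges of the first from black to white, and those of the second from white to black. A splitting of $\Sigma$ into two perfect matchings is then the same as an orientation of its cycles. Since $\T$ is bipartite, every spanning multigraph $\Sigma$ with all degrees equal to two can be split, and
\begin{equation}\label{eq:weight}
\PP(\Sigma)=2^{\#\{\text{cycles of }\Sigma\}}/Z(\emptyset)^2 .
\end{equation}

Let $f_1,\ldots,f_k$ be vertex-disjoint edges and $\epsilon\in\{\pm1\}^k$. Let $S_\epsilon$ contain the black endpoint of $f_i$ when $\epsilon_i=1$, and its white endpoint otherwise. Call $\Sigma$ \textit{compatible} with $\epsilon$ if every $f_i$ lies on a cycle and the signs $\epsilon_i$ alternate around each cycle. Let $j(\Sigma)$ be the number of cycles containing some $f_i$.

\begin{lemma}\label{lm:cut}
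$G(S_\epsilon)\,G(S_{-\epsilon})=\EE\left[2^{-j(\Sigma)}\,\ind_{\{\Sigma\text{ is compatible with }\epsilon\}}\right]$.
\end{lemma}

\bp{} Let $N,N'$ be perfect matchings of $\T\setminus S_\epsilon$ and $\T\setminus S_{-\epsilon}$. Then $\Sigma=N+N'+f_1+\cdots+f_k$ has all degrees equal to two. In the orientation defined by $(N,N')$, both endpoints of $f_i$ are sinks if $\epsilon_i=1$, and both are sources otherwise. Each path between consecutive edges $f_i$ must run from a source to a sink, which is possible exactly when $\Sigma$ is compatible. The cycles containing no $f_i$ may be oriented freely. Now compare with (\ref{eq:weight}). \ep

Write $f\lra f'$ when $f$ and $f'$ lie on the same cycle. The case $k=2$, which is essentially the link between monomers and cycles used in \cite{QT}, reads
\begin{equation}\label{eq:two}
\PP(f_1\lra f_2)=2\,G(S_{(1,-1)})\,G(S_{(-1,1)}).
\end{equation}
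Define the \textit{mass} of a cycle $\gamma$ as $D(\gamma)=|\gamma|/(dn)$.

\begin{corollary}\label{co:equi}
For $2r<L$,
$$\EE\sum_\gamma\big(D_{0,r}(\gamma)-D(\gamma)\big)^2\le Cr^{-d/4},\qquad\text{and}\qquad \EE\sum_\gamma D(\gamma)^2=2\bar g^2+O(n^{-1/4}).$$
\end{corollary}

\bp{} By (\ref{eq:two}) and Lemma \ref{lm:two}, $\sum_{f'}|\PP(f\lra f')-2\bar g^2|^4\le C$ for every $f$. So the mean of $\PP(f\lra f')$ over any $m$ edges $f'$ is $2\bar g^2+O(m^{-1/4})$. Both claims follow, the first after expanding the square. \ep

We also need the case $k=4$. When $f_3\lra f_4$, these two edges cut their cycle into two arcs, which we take to be half-open. Let $\chi_\gamma$ be the difference of the indicators of the two arcs if $\gamma$ is that cycle, and the indicator of $\gamma$ otherwise. Then
\begin{equation}\label{eq:four}
\EE\Big[\ind_{f_3\lra f_4}\sum_\gamma\chi_\gamma(f_1)\chi_\gamma(f_2)\Big]=-\sum_{\epsilon_1+\cdots+\epsilon_4=0}\epsilon_1\epsilon_2\,G(S_\epsilon)G(S_{-\epsilon}).
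\end{equation}
To see this, apply Lemma \ref{lm:cut} to the right side and compute the contribution of a given $\Sigma$. If one cycle contains all four edges, two sign patterns are compatible. They contribute $1$ if $f_1,f_2$ lie on the same arc, and $-1$ otherwise. If the edges lie on two cycles as $\{f_1,f_2\}$ and $\{f_3,f_4\}$, four patterns are compatible and they contribute $1$. For the other two pairings the four patterns cancel. In all remaining cases no pattern is compatible.

\section{The local weak limit}\label{sec:limit}

\subsection{Strands and loops}\label{sec:loops}

We take a local limit that remembers how paths close up far away. Let $\Lambda$ be a box of $\Z^d$, viewed as a subset of $\T$ for large $L$. The edges of $\Sigma$ that leave $\Lambda$ are joined in pairs by \textit{outer arcs}. The \textit{record} of $\Lambda$ consists of this pairing, of the lengths of the outer arcs divided by $dn$, and of the ratios of these lengths, viewed in $[0,\infty]$.

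All these data lie in compact spaces. Given any sequence $L\to\infty$, we may therefore pass to a subsequence along which $\bar g$ and $c_L$ converge, and along which $(M,M')$ and all the records converge jointly in law. From now on we work with this limit, keeping the same notation. It is translation invariant, and $M,M'$ are independent with a common law $\mu$.

The infinite components of $\Sigma$ are bi-infinite paths, which we call \textit{strands}. Each strand has two \textit{rays}, that is, half-strands considered up to finite changes. The records tell us whether two edges lie on the same cycle of the torus, and we call the resulting classes \textit{loops}. A loop is either a finite cycle or a union of strands. It has a cyclic order up to reversal, and a mass $D(\gamma)$. If $\xi$ is a ray and $f$ is an edge on another strand of the same loop, the records also define the \textit{relative position} $U_\xi(f)\in[0,1]$. This is the fraction of the loop that is covered before reaching $f$ when one leaves along $\xi$. It makes sense even when $D(\gamma)=0$.

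A \textit{modification} is obtained by changing the edges of $\Sigma$ inside a box, keeping all degrees equal to two and keeping the records of all boxes that contain it. By (\ref{eq:weight}), given $\Sigma$ outside the box and those records, each way of filling the box has conditional probability proportional to
\begin{equation}\label{eq:dlr}
2^{\#\{\text{loops meeting the box}\}}.
\end{equation}
In particular, \textit{an almost sure property of $\Sigma$ and its loops holds almost surely for all modifications.}

We will use the following consequences of translation invariance. They remain valid after adding invariant random marks.
\begin{enumerate}
\item[(a)] By mass transport, the configuration seen from the successive edges of a strand is stationary. A bounded equivariant function $\varphi$ of a strand edge therefore has the same average $\bar\varphi$ along both rays. The functions $\varphi$ and $\bar\varphi$ have the same spatial average. An equivariant event that occurs on a strand occurs there with positive frequency.
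\item[(b)] Each class of a stationary random partition of the edges of $\Z^d$, or of a subset of them, has a density $\lim_rD_{0,r}$. The same holds on $\Z$, with equal densities in the two directions. Indeed, keep each class with probability $1/2$ and apply the ergodic theorem to the union of the kept classes, before and after changing the decision for one class.
\item[(c)] Let $(P_t)_{t\in\Z}$ be a strand and let $K<\infty$. The times $t>0$ at which $P_t$ is within distance $K$ of $\{P_s:s\le0\}$ have density zero. Indeed, the largest $|s-t|$ with $|P_s-P_t|\le K$ is a finite stationary function of $t$.
\end{enumerate}

Corollary \ref{co:equi} passes to the limit and shows that \textit{the density of each loop equals its mass}. It also shows that the ranked masses on the torus are within $O(r^{-d/8})$, in mean $\ell^2$ distance, of the ranked local densities $D_{0,r}(\gamma)$. Hence they converge in law in $\ell^2$ to the ranked masses of the loops, and
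\begin{equation}\label{eq:moment}
\EE\sum_\gamma D(\gamma)^2=2\lim\bar g^2>0 .
\end{equation}

\subsection{Strands have density zero}

\begin{proposition}\label{pr:zero}
Almost surely, every strand has density zero.
\end{proposition}

\bp{} Let $R\ge r$. Choose $f_1,\ldots,f_4$ independently and uniformly among the edges based in $\Lambda_R$, and let $x_1,x_2$ be the base points of $f_1,f_2$. Consider
$$\EE\Big[\ind_{f_3\lra f_4}\sum_\gamma\big(D_{x_1,r}(\chi_\gamma)-D_{x_2,r}(\chi_\gamma)\big)^2\Big].$$
Expanding the square expresses this through averages of the left side of (\ref{eq:four}), with coefficients $1,1,-2$. In each average, the first coordinates of the four edges are $\sqrt r$-separated except with probability $O(r^{-1/2})$. By Lemma \ref{lm:four}, each average equals $2\lim c_L^2+O(r^{-1/16})$. So the displayed quantity is $O(r^{-1/16})$.

If $f_3$ and $f_4$ lie on the same strand, let $I$ be the finite arc between them. Otherwise let $I=\emptyset$. In the first case $2\ind_I=\ind_\gamma\pm\chi_\gamma$, where $\gamma$ is their loop. Together with Corollary \ref{co:equi}, this gives
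\begin{equation}\label{eq:arc}
\EE\big(D_{x_1,r}(I)-D_{x_2,r}(I)\big)^2\le Cr^{-1/16}.
\end{equation}

Now let $R\to\infty$. A strand $P$ of density $\delta(P)$ contains all four edges with asymptotic probability $\delta(P)^4$. By exchangeability, $f_1\in I$ and $f_2\notin I$ in one sixth of these cases. The part of the strand through $f_i$ between its first and last visits to $x_i+\Lambda_{r+1}$ has a length which is tight, by stationarity. With probability tending to one it thus avoids $f_3$ and $f_4$, for $i=1,2$. In that case $D_{x_1,r}(I)=D_{x_1,r}(P)$ and $D_{x_2,r}(I)=0$. Finally, by (b) and stationarity, $D_{x_1,r}(P)-\delta(P)\to0$ in probability as $r\to\infty$, uniformly in $R$. So (\ref{eq:arc}) yields $\frac16\EE\sum_P\delta(P)^6=0$. \ep

\subsection{Repairing a matching}

Let $p=(p_u)$ be a probability vector indexed by the $2d$ directions $u=\pm\be_i$. For a matching $N$ of $\Z^d$, define
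$$J(x)=\sum_u\big(p_u-\ind_{\{x,x+u\}\in N}\big)\,u\quad\text{for black }x,\qquad J(x)=0\quad\text{for white }x.$$
Let $J_m(x)$ be the mean of $J$ over $x+\Lambda_m$. Call $N$ \textit{balanced} if it leaves only finitely many vertices uncovered and if, for some $p$ with positive entries,
\begin{equation}\label{eq:bal}
\lim_{m\to\infty}\limsup_{r\to\infty}\ r^{-d}\sum_{x\in\Lambda_r}|J_m(x)|=0 .
\end{equation}
Changing $N$ on a set of density zero does not affect (\ref{eq:bal}). The \textit{excess} of a finite set is its number of black vertices minus its number of white vertices. The next lemma is a relative of the patching theorem of \cite{CSW}.

\begin{lemma}\label{lm:repair}
Let $N$ be balanced. Let $F$ be a finite set that meets each line parallel to $\be_1$ in an interval, and has the same excess as the set of vertices uncovered by $N$. Then some perfect matching of $\Z^d\setminus F$ differs from $N$ on finitely many edges.
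\end{lemma}

\bp{} Here constants may depend on $N$, $F$ and $p$. Delete from $N$ the edges that touch $F$. Equally many black and white vertices of $\Z^d\setminus F$ are now uncovered. Orient the edges of $\Z^d\setminus F$ from white to black if they are in $N$, and from black to white otherwise. It suffices to find a directed path from an uncovered black vertex to an uncovered white vertex, since we may then augment $N$ along it and repeat.

Suppose that there is no such path. Choose an uncovered black vertex $x$ and an uncovered white vertex $y$. Let $W$ be the set of vertices reachable from $x$, and $W'$ the set of vertices from which $y$ is reachable. These sets are disjoint. If $W$ were finite, its black vertices would have fewer neighbours than their own number. This is impossible, because $\Z^d\setminus F$ has a perfect matching by edges parallel to $\be_1$. So $W$ is infinite, and likewise $W'$.

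Give the edge $\{z,z+u\}$, with $z$ black, the flow $\phi=|p_u-\ind_{\{z,z+u\}\in N}|$ in the direction of its orientation. Then $c\le\phi\le1$, and $\phi$ is divergence-free outside a finite set. No arc leaves $W$. Summation by parts gives, for every finitely supported $h\colon\Z^d\to[0,1]$,
\begin{equation}\label{eq:parts}
\sum_{\substack{a\to b\\ a\notin W,\ b\in W}}\phi(a,b)\,h(b)=\sum_{\substack{a\to b\\ a,b\in W}}\phi(a,b)\,\big(h(a)-h(b)\big)+O(1).
\end{equation}

First take $h=\ind_{\Lambda_r}$, and put $v(r)=|W\cap\Lambda_r|$. As $W$ is infinite and connected, $v(r+1)-v(r)\ge1$ for large $r$. So (\ref{eq:parts}) shows that $W\cap\Lambda_r$ has at most $C(v(r+1)-v(r))$ boundary edges. This has two consequences. The set $W$ has $O(r^{d-1})$ boundary edges in $\Lambda_r$. By the isoperimetric inequality, $v(r)^{1-1/d}\le C(v(r+1)-v(r))$, whence $v(r)\ge cr^d$ for large $r$. The same holds for $W'$. The relative isoperimetric inequality in $\Lambda_r$ now shows that $W$ has at least $cr^{d-1}$ boundary edges in $\Lambda_r$.

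Next take $h(z)=\psi(z/r)$, where $\psi$ is smooth, equal to one on $[-1,1]^d$ and supported in $[-2,2]^d$. The left side of (\ref{eq:parts}) is at least $cr^{d-1}$. The right side is
$$-\frac1r\sum_z\ind_W(z)\,\nabla\psi(z/r)\cdot J(z)+O(r^{d-2}).$$
The function $\ind_W\nabla\psi(\cdot/r)$ has total variation $O(r^{d-1})$, so replacing $J$ by $J_m$ changes this expression by $O(mr^{d-2})$. By (\ref{eq:bal}) it is $o(r^{d-1})$, a contradiction. \ep

\subsection{Ergodicity}

\begin{lemma}\label{lm:mme}
The law $\mu$ has maximal entropy among translation-invariant laws on perfect matchings of $\Z^d$, and $M$ is almost surely balanced.
\end{lemma}

\bp{} Inside a box of side $L$, a perfect matching of $\Z^d$ induces a perfect matching of $\T\setminus S$ for some subset $S$ of the boundary. By Lemma \ref{lm:two}, at most $e^{O(L^{d-1})}Z(\emptyset)$ patterns can occur. So every periodic law has entropy per vertex at most $\liminf n^{-1}\log Z(\emptyset)$. Conversely, Shearer's inequality applied to the translates of a fixed box shows that the entropy of $\mu$ is at least this quantity. It is at least $\frac12\log(2d/e)$, by the van der Waerden bound for permanents \cite{Ego}.

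Almost every ergodic component of $\mu$ under the even translations has maximal entropy as well. For such a component, let $s$ be the mean vector from a black vertex to its partner. If $\|s\|_1=1$, only $d$ of the $2d$ directions are used. Bregman's inequality \cite{Bregman} says that a bipartite graph with $2k$ vertices and degrees at most $d$ has at most $(d!)^{k/d}$ perfect matchings. The entropy would then be at most
$$\frac{\log d!}{2d}\le\frac12\log\frac{d+1}2<\frac12\log\frac{2d}e,$$
since $d\ge3$. Hence $\|s\|_1<1$, and $s=\sum_up_uu$ for some $p$ with positive entries. The ergodic theorem gives (\ref{eq:bal}). \ep

\begin{proposition}\label{pr:erg}
The law $\mu$ is tail trivial. In particular, $(M,M')$ is ergodic.
\end{proposition}

\bp{} We use the Lanford--Ruelle theorem \cite{LR,BSt}: a measure of maximal entropy for a shift of finite type is \textit{Gibbs}, meaning that given the configuration outside a finite set, it is uniform among the admissible extensions. Let $\pi_M$ be the limit, as $r\to\infty$, of the uniform law on the perfect matchings that agree with $M$ outside $\Lambda_r$. It is the conditional law of $M$ given the tail $\sigma$-field. We must show that $\pi_M=\pi_{M'}$ almost surely.

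\textbf{Relabelling.} Split $\Sigma$ again into a pair $(N,N')$, by orienting all its cycles and strands with independent fair coins. In a box, the new pair has maximal conditional entropy given $\Sigma$, up to one bit for each path leaving the box. So $(N,N')$ has at least the entropy of $(M,M')$, and is therefore Gibbs for the shift of pairs. Its conditional law given the tail is $\pi_N\otimes\pi_{N'}$.

\textbf{The sum has the same conditional law.} Let $A$ be the set of edges touching a fixed box, and let $\Sigma_u$ be the restriction of $\Sigma$ to $A+u$. Let $\Theta_u$ and $\Theta'_u$ be the laws of $\Sigma_u$ under $\pi_M\otimes\pi_{M'}$ and $\pi_N\otimes\pi_{N'}$. We claim that $\Theta_0=\Theta_0'$.

Fix a large $m$, and order the points $u\in m\Z^d\cap\Lambda_R$. Let $Y$ be the restriction of $(M,M')$ to the edges leaving $\Lambda_{R+m}$. By the chain rule for mutual information,
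$$\sum_uI\big(\Sigma_u;Y\mid\Sigma_{u'},\,u'<u\big)\le H(Y)=O((R+m)^{d-1}).$$
By the Gibbs property, conditioning $\Sigma_u$ on $Y$ and the earlier $\Sigma_{u'}$ amounts to conditioning on the earlier $\Sigma_{u'}$ and on the whole pair outside $\Lambda_{R+m}$. This $\sigma$-field contains the tail, and is contained in the one generated by the pair outside $u+\Lambda_{m/2}$. By reverse martingale convergence, the resulting conditional law is within $\varepsilon_m$ of $\Theta_u$ in $L^1$, where $\varepsilon_m>0$ tends to zero. Let $R\to\infty$ and apply Pinsker's inequality. For most $u$, the conditional law of $\Sigma_u$ given the earlier $\Sigma_{u'}$ alone is then within $2\varepsilon_m$ of $\Theta_u$. The same argument applies to $(N,N')$ and $\Theta_u'$. The claim follows by stationarity, on letting $m\to\infty$.

\textbf{Factorization.} Put $\Pi_M(t)=\int\prod_{e\in A\cap\omega}t_e\;\pi_M(d\omega)$. The claim says that
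$$\Pi_M\Pi_{M'}=\Pi_N\Pi_{N'} .$$
By Lemma \ref{lm:mme}, and Lemma \ref{lm:repair} with $F$ the two endpoints of an edge, almost surely every edge can be inserted into $M$ by a finite change. Since $\pi_M$ is Gibbs and almost surely supported on such matchings, every variable appears in $\Pi_M$. The factors of a multi-affine polynomial use disjoint sets of variables. Adjacent edges never appear in the same monomial, so they belong to the same factor. Hence $\Pi_M$ and $\Pi_{M'}$ are irreducible. The polynomials $\Pi_N,\Pi_{N'}$ are non-constant, and all four polynomials equal one at $t=(1,\ldots,1)$. Unique factorization, applied for every box, yields
$$\{\pi_N,\pi_{N'}\}=\{\pi_M,\pi_{M'}\}.$$

\textbf{Conclusion.} Fix a cylinder event and let $E_u$ be its translate by $u$. Put $\Delta_u=\pi_M(E_u)-\pi_{M'}(E_u)$, and define $\tilde\Delta_u$ in the same way from $(N,N')$. We have shown that $\tilde\Delta_u=\pm\Delta_u$, with a sign that does not depend on $u$. Thus
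\begin{equation}\label{eq:sq}
\EE\Big(\frac1{|\Lambda_R|}\sum_{u\in\Lambda_R}\Delta_u\tilde\Delta_u\Big)^2\ge\big(\EE\Delta_0^2\big)^2 .
\end{equation}
On the other hand, approximate $\pi_N(E_0)$ in $L^2$ by a local function $\varphi(N)\in[0,1]$, with translates $\varphi_u$. Given $(M,M')$, the variables $\varphi_u(N)-\varphi_u(N')$ are centred. Two of them are conditionally independent unless some component of $\Sigma$ meets both windows. By Proposition \ref{pr:zero}, the expected proportion of such pairs in $\Lambda_R$ tends to zero. So the left side of (\ref{eq:sq}) tends to zero, and $\Delta_0=0$. \ep

By (\ref{eq:moment}), some loop has positive density with positive probability. By Proposition \ref{pr:zero}, such a loop contains infinitely many strands. Ergodicity now shows that there are almost surely infinitely many strands, and that their union has a deterministic density $\rho>0$.

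\section{Switches}\label{sec:switch}

Let $B=\{0,1\}^3\times\{0\}^{d-3}$, and write its vertices as binary words. Its \textit{legs} are the four edges parallel to $\be_1$ that leave $B$ from $000$, $110$, $100$ and $111$. Two legs have a black outer endpoint, and two have a white one. Consider the following three \textit{fillings} of $B$.
\begin{center}
\begin{tabular}{ll|l}
\multicolumn{2}{c|}{inner paths}&doubled edges\\\hline
$000,010,110$&$100,101,111$&$\{001,011\}$\\
$000,100$&$110,111$&$\{010,011\}$, $\{001,101\}$\\
$000,001,101,111$&$100,110$&$\{010,011\}$
\end{tabular}
\end{center}
They realize the three possible pairings of the legs. A translate of $B$ is a \textit{contact} if $\Sigma$ contains its four legs and one of these fillings, and both inner paths lie on strands. A contact is a \textit{switch} if these two strands are distinct. To \textit{toggle} a switch is to replace its filling by another one. This is a modification, and it can join any two of the four rays concerned.

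\subsection{Existence}

\begin{lemma}\label{lm:exist}
Almost surely the following statements hold.
\begin{enumerate}
\item There exists a switch.
\item Colour each strand red or blue, using both colours, and give each ray the colour of its strand. Then some modification contains a strand with one red ray and one blue ray.
\end{enumerate}
\end{lemma}

\bp{} Choose a red strand and a blue strand. On each of them, delete one edge of $M$, and exchange $M$ and $M'$ along the half-strand that starts at the white endpoint of that edge. We obtain matchings $N$ and $N'$ which leave two black and two white vertices uncovered, respectively. Both are balanced, by Proposition \ref{pr:zero} and Lemma \ref{lm:mme}. In the orientation defined by $(N,N')$, the four rays of the chosen strands point inwards. Every other strand has one inward and one outward ray.

Let $F$ be the union of $B$ and the two black outer endpoints of its legs. Define $F'$ in the same way with the white outer endpoints. Lemma \ref{lm:repair} turns $N$ and $N'$, by finite changes, into perfect matchings $\tilde N$ of $\Z^d\setminus F$ and $\tilde N'$ of $\Z^d\setminus F'$. Adding the legs and a filling to $\tilde N+\tilde N'$ gives a modification of $\Sigma$. In the orientation defined by $(\tilde N,\tilde N')$, the four outer endpoints are sinks and there is no source. So they start four disjoint infinite paths, and $B$ is a switch. Thus switches exist with positive probability, and almost surely by ergodicity.

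For the second claim, take a box containing all the finite changes, and consider the finitely many rays of the paths that meet it. In each colour, the inward rays outnumber the outward rays by two. Each bi-infinite path of $\tilde N+\tilde N'$ joins an inward ray to an outward ray. If one of these paths has both colours, we are done. Otherwise two red rays and two blue rays are attached to the legs, and a suitable filling joins a red ray to a blue one. \ep

\subsection{Connectivity}

\begin{proposition}\label{pr:conn}
Almost surely, any two strands are linked by a finite chain of strands in which consecutive strands share a switch.
\end{proposition}

\bp{} Let $\cG$ be the graph formed by the strands, together with an edge between the two inner paths of each contact. Its law is translation invariant and its edges have bounded length. By the Burton--Keane argument \cite{BK}, every component of such a graph has at most two ends. A modification changes $\cG$ in finitely many places only.

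\textbf{In a two-ended component, the two rays of each strand tend to different ends.} Suppose that both rays of a strand $(P_t)$ tend to the end $\omega$. Let $W_t$ be the ball of radius $K$ around $P_t$ in $\cG$, where $K$ is so large that $W_0$ separates the two ends. By (a), $W_t$ separates them for a positive density of times $t>0$. For large $t$, the ball $W_t$ lies on the $\omega$ side of $W_0$. So $P_0$ is joined to the other end without meeting $W_t$. When $W_t$ is separating, the half-strand $(P_s)_{s\le0}$ must then meet $W_t$. This contradicts (c).

\textbf{A component containing a switch has one end.} Otherwise, each of the two strands through the switch has a ray tending to a given end $\omega$. Toggle the switch so as to join these two rays. In this modification, the component of the switch has at least two ends, hence exactly two. It contains a strand whose rays tend to the same end, contrary to the previous step.

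\textbf{There is one component.} By Lemma \ref{lm:exist}, some component contains a switch. It has one end and at least four rays. Colour its strands red, and suppose that other strands exist. Colour them blue, and apply Lemma \ref{lm:exist}. In the resulting modification, consider the component of a strand with both colours. Outside a large box, the red rays still belong to a single infinite piece of $\cG$, and this piece contains no blue ray. So the component has at least two ends. It also contains at least two strands, and therefore a switch. This contradicts the second step. \ep

\section{Proof of Theorems \ref{th:PD} and \ref{th:gap}}\label{sec:proof}

When a strand passes through a switch, we call the other inner path its \textit{partner}. For a ray $\xi$ and a set of edges $A$, let $q_\xi(A)$ be the asymptotic number, per step along $\xi$, of switches whose partner lies in $A$. Let $\bar\xi$ be the other ray of the same strand. We have
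\begin{equation}\label{eq:sym}
q_\xi(A)=q_{\bar\xi}(A)
\end{equation}
in the following cases, in which both limits exist:
\begin{itemize}
\item $A$ is the set of all edges, by (a);
\item $A$ is a loop, by (b) applied along the strand;
\item $A$ is $\{U_\xi\le s\}$ or $\{U_\xi<s\}$, simultaneously for all $s$, by (a) and the Glivenko--Cantelli theorem for stationary sequences.
\end{itemize}

Suppose that $\xi$ is one of the four rays attached to a switch. The contacts between $\xi$ and each of the other three rays have frequency zero along $\xi$. This follows from (c), applied after a toggle that joins the two rays. Consequently, \textit{toggling the switch does not change $q_\xi(A)$, nor does adding to $A$ or removing from $A$ any of the four half-strands.} We use this without further mention.

\subsection{Every ray sees each loop in proportion to its mass}

\begin{proposition}\label{pr:freq}
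There is a constant $\kappa>0$ such that almost surely, for every ray $\xi$ and every loop $\gamma$,
$$q_\xi(\text{all edges})=\kappa,\qquad q_\xi(\gamma)=\kappa\,D(\gamma)/\rho .$$
\end{proposition}

\bp{} Let two strands $P$ and $Q$ share a switch. Let $\xi$ be a ray of $P$ and $\eta$ a ray of $Q$. Joining them by a toggle and applying (\ref{eq:sym}) shows that their total frequencies agree. By Proposition \ref{pr:conn}, the total frequency is the same for all rays. It is deterministic by ergodicity, and positive by (a).

We next show that $q_\xi(\gamma)=q_\eta(\gamma)$. By (\ref{eq:sym}), it does not matter which rays of $P$ and $Q$ are used. There are three cases.

\textbf{Neither strand lies in $\gamma$.} Joining $\xi$ to $\eta$ leaves $\gamma$ unchanged, so (\ref{eq:sym}) applies.

\textbf{Both strands lie in $\gamma$.} The outside of the switch joins the four legs in pairs. The filling that repeats this pairing produces two loops, and the other two fillings produce one. So some toggle keeps $\gamma$ a single loop, up to finitely many edges. It joins a ray of $P$ to a ray of $Q$, and (\ref{eq:sym}) applies again.

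\textbf{The strands lie in different loops $\gamma\supseteq P$ and $\gamma'\supseteq Q$.} We treat $\gamma$ and $\gamma'$ together. Any toggle merges them, so that
\begin{equation}\label{eq:merge}
q_\xi(\gamma)+q_\xi(\gamma')=q_\eta(\gamma)+q_\eta(\gamma').
\end{equation}
Let $a\in[0,1]$ be the fraction of the merged loop that comes from $\gamma$. By symmetry we may assume that $a>0$.

Join $\eta$ to $\xi$. Leaving along $\xi$, one now covers $\gamma$ first and $\gamma'$ afterwards. The set $\{U_\xi\le a/2\}$ of the merged loop is therefore the set $\{U_\xi\le1/2\}$ of $\gamma$. By (\ref{eq:sym}), it has the same frequency along $\eta$ as along $\xi$. Next join $\eta$ to $\bar\xi$ instead. The set $\{U_{\bar\xi}<1/2\}$ of $\gamma$ has the same frequency along $\eta$ as along $\bar\xi$. By (\ref{eq:sym}) in the original configuration, this is also its frequency along $\xi$. These two sets partition $\gamma\setminus P$, so $q_\xi(\gamma)=q_\eta(\gamma)$. Equation (\ref{eq:merge}) gives the same equality for $\gamma'$.

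By Proposition \ref{pr:conn}, $q_\xi(\gamma)=q(\gamma)$ does not depend on $\xi$. To identify this value, fix $\varepsilon>0$. Only finitely many loops satisfy $q(\gamma)+D(\gamma)\ge\varepsilon$. If there are any, mark one of them uniformly at random; this marking is translation invariant. We compute in two ways, using (a), the spatial density of inner paths of switches that lie in the marked loop $\gamma$. Counting along the strands of $\gamma$ gives $\kappa D(\gamma)$. Counting them as partners, along all strands, gives $\rho\,q(\gamma)$. As $\varepsilon$ is arbitrary, the proposition follows. \ep

\subsection{Splitting is uniform}

\begin{proposition}\label{pr:unif}
Almost surely every strand lies in a loop of positive mass, and $\sum_\gamma D(\gamma)=\rho$. Along any ray $\xi$, the relative positions $U_\xi$ of the partners that lie in the loop of $\xi$ are asymptotically uniform on $[0,1]$.
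\end{proposition}

\bp{} Let $\xi$ be a ray of a strand $P$ in a loop $\gamma$. Suppose that some switch on $P$ has its partner in $\gamma$. By (a), such switches have positive frequency, so $D(\gamma)>0$ by Proposition \ref{pr:freq}. Index them by $i\in\Z$ in their order along $P$, and let $u_i$ be the relative position of the $i$-th partner. The partners are also ordered by the time at which they are reached when one leaves along $\xi$. Ties involve a bounded number of indices and may be ignored.

Toggle switch $i$ so as to split $\gamma$. One of the two new loops is the arc from $\xi$ to the $i$-th partner, and it has mass $u_iD(\gamma)$. Apply Proposition \ref{pr:freq} to this modification, for both rays $\xi$ and $\bar\xi$. It shows that the indices $j$ whose partner is reached before the $i$-th one have density $u_i$, both as $j\to+\infty$ and as $j\to-\infty$.

By stationarity, this convergence is uniform over a set of indices $i$ of density arbitrarily close to one. Hence among the partners $1,\ldots,k$, the rank of the $i$-th is $ku_i+o(k)$ for all but $o(k)$ indices. The ranks form a permutation of $\{1,\ldots,k\}$, so the $u_i$ are asymptotically uniform. In particular, by (a), no $u_i$ equals $0$ or $1$.

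Now suppose that a strand lies in a loop of mass zero. By Proposition \ref{pr:conn}, it passes through a switch. We have just seen that the partner cannot lie in the same loop. Toggle the switch to merge the two loops. In this modification, the switch has both inner paths in one loop, which must therefore have positive mass. The relative position of the partner is then $0$ or $1$, a contradiction.

Finally, the loops of mass at least $\varepsilon$ are finite in number, and as $\varepsilon\to0$ their union increases to the union of all strands. The ergodic theorem and monotone convergence give $\sum_\gamma D(\gamma)=\rho$. \ep

\subsection{The split-merge chain}

Consider the set of sequences $p_1\ge p_2\ge\ldots\ge0$ with $\sum_ip_i=1$. One step of the \textit{split-merge chain} picks two parts independently, with probabilities $p_i$. It merges them if they are distinct, and otherwise splits the chosen part at a uniform point. Diaconis, Mayer-Wolf, Zeitouni and Zerner \cite{DMZZ} proved that $\mathrm{PD}(1)$ is the only invariant probability measure of this chain.

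\medskip
\bp{ of Theorem \ref{th:PD}} Let $p$ be the ranked sequence of the numbers $D(\gamma)/\rho$. It has sum one by Proposition \ref{pr:unif}.

Condition on the event that $B$ is a switch, and order its two inner paths at random. By translation invariance, the resulting law is obtained by counting switches in space, and by (a) we may count them along strands. The strands of a loop $\gamma$ have total density $D(\gamma)$, and each of them meets switches at the same deterministic rate $\kappa$. Along each strand, the partners are described by Propositions \ref{pr:freq} and \ref{pr:unif}. Hence, under the conditioning:
\begin{itemize}
\item the sequence $p$ keeps its original law;
\item given $p$, the loops of the two inner paths are independent picks with probabilities $p_i$;
\item if the two loops coincide, the relative position of the second path is uniform.
\end{itemize}

Now resample the filling of $B$ among the three possible ones, conditionally on the outside. This preserves the conditioned law. By (\ref{eq:dlr}), the filling that produces two loops has probability $1/2$, and each of the other two has probability $1/4$. So two distinct loops are merged with probability $1/2$. A single loop is split, at the position of the second path, with probability $1/2$. In the remaining cases $p$ is unchanged. The law of $p$ is therefore invariant under the split-merge chain, and it equals $\mathrm{PD}(1)$.

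Under $\mathrm{PD}(1)$ we have $\EE\sum_ip_i^2=1/2$. Equation (\ref{eq:moment}) thus gives $\rho=2\lim\bar g$. By Section \ref{sec:loops}, the ranked masses $\ell_i/(dn)$ on the torus converge in law in $\ell^2$ to $\rho\,p$. Since $\varrho_L=2d\bar g$, this is the assertion of the theorem along our subsequence. Every sequence $L\to\infty$ contains such a subsequence, so the theorem follows. \ep

\bp{ of Theorem \ref{th:gap}} If the theorem fails, there are $\varepsilon>0$, $K_j\to\infty$ and $L_j\to\infty$ such that $\PP(K_j<\ell(0)<L_j^d/K_j)\ge\varepsilon$ on the torus of side $L_j$. In a subsequential limit, the origin then lies with probability at least $\varepsilon$ on a strand whose loop has mass zero. This contradicts Proposition \ref{pr:unif}. \ep

\end{document}
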